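\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{S}^1}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bc}{\bar c}
\newcommand{\tD}{\widetilde D}
\newcommand{\ep}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}}

\begin{document}
\title{Stable finite-time blow-up for the Hasselmann equation\\ without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
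We prove that the kinetic equation for deep-water gravity waves, with its exact interaction coefficient, has smooth positive solutions of finite energy which blow up in finite time. The data form an open set and obey no symmetry: the spectrum is arbitrary at bounded wave numbers, and has a nearly isotropic tail slightly steeper than $|k|^{-19/4}$. We determine the blow-up rate and show that the singularity forms at infinite wave number.
\end{abstract}

{\bf Keywords:} wave turbulence, Hasselmann equation, gravity waves, finite-time blow-up

{\bf MSC:} 35B44; 45G05; 76B15; 35Q20

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Weak turbulence of gravity waves}

The spectrum of a random sea of small steepness is described by a 4-wave kinetic equation, derived by Hasselmann \cite{Has} and used in operational wave forecasting. Zakharov and Filonenko \cite{ZF} found its stationary solution $|k|^{-4}$, which carries a constant flux of energy to small scales. The tail of this solution holds a finite amount of energy. In this situation the physical theory predicts that the cascade reaches infinite wave numbers in finite time \cite{FS,ZLF}, so that regular solutions should break down. The purpose of this article is to prove that they do, for an open set of non-isotropic data.

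\subsection{The Hasselmann equation and its first properties}

The unknown is the wave action density $n(t,k)\ge0$, $k\in\R^2$, and the dispersion relation is $\omega(k)=|k|^{1/2}$. With $n_i=n(t,k_i)$ and $\omega_i=\omega(k_i)$, the equation is
\begin{equation}\label{H}
\begin{split}
\partial_t n_1=\cQ[n](k_1):=\int_{\R^6}&|T|^2\,\delta(k_1+k_2-k_3-k_4)\,\delta(\omega_1+\omega_2-\omega_3-\omega_4)\\
&\times\big[n_3n_4(n_1+n_2)-n_1n_2(n_3+n_4)\big]\,dk_2\,dk_3\,dk_4 .
\end{split}
\end{equation}
The action $\int n\,dk$, the momentum $\int kn\,dk$ and the energy $\int\omega n\,dk$ are formally conserved. The coefficient $T$ is rotation invariant and homogeneous of degree $3$. Hence \eqref{H} is invariant under rotations and under the scaling
\begin{equation}\label{scaling}
n(t,k)\mapsto\lambda^{s}n(t,\lambda k),\qquad s:=\tfrac{19}{4}.
\end{equation}

\subsection{The interaction coefficient}

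We use Webb's form of the coefficient \cite{Webb,DH}. On resonant quartets, the coefficients of Hasselmann and of Zakharov agree \cite{DL}. Up to a constant factor, which fixes the unit of time, $T=G/\sqrt{\omega_1\omega_2\omega_3\omega_4}$. Here, with $\omega_+=\omega_1+\omega_2$,
\begin{equation}\label{Webb}
\begin{split}
G={}&\frac{2\omega_+^2(|k_1||k_2|-k_1\cdot k_2)(|k_3||k_4|-k_3\cdot k_4)}{|k_1+k_2|-\omega_+^2}-\frac14(k_1\cdot k_2+k_3\cdot k_4)\,\omega_+^4\\
&+\sum_{(i,j)=(3,4),(4,3)}\Big\{\frac{2(\omega_1-\omega_i)^2(|k_1||k_i|+k_1\cdot k_i)(|k_2||k_j|+k_2\cdot k_j)}{|k_1-k_i|-(\omega_1-\omega_i)^2}\\
&\hspace{4cm}+\frac14(k_1\cdot k_i+k_2\cdot k_j)(\omega_1-\omega_i)^4\Big\}\\
&+\frac12\big[(k_1\cdot k_2)(k_3\cdot k_4)+(k_1\cdot k_3)(k_2\cdot k_4)+(k_1\cdot k_4)(k_2\cdot k_3)\big]\\
&+\frac52\prod_i|k_i|+\omega_+^2(\omega_1-\omega_3)^2(\omega_1-\omega_4)^2\sum_i|k_i| .
\end{split}
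\end{equation}
On resonant quartets $G$ is invariant under $k_1\leftrightarrow k_2$, under $k_3\leftrightarrow k_4$, and under the exchange of the two pairs.

The regime of two long and two short waves will be decisive. The behavior of $T$ there, the resulting diffusion of the short waves, and the role of the exponent $19/4$ are known in the physics literature \cite{Zak,GZ}; see also \cite{KNPS}. A rigorous upper bound on $T$ in this regime is due to Pan and Wu \cite{PW}. We rederive what we need in Section \ref{S3}.

\subsection{Rigorous results on the Hasselmann equation and related models}

For the Schr\"odinger dispersion relation and a constant coefficient, Germain, Ionescu and Tran \cite{GIT} proved local well-posedness in nearly critical weighted spaces, without isotropy. Their method is to regard the collision operator as a Radon transform along the resonant manifold, to parameterize this manifold, and to deduce bounds on the collision frequencies that are sharp with respect to scaling. The one-dimensional kinetic MMT model is treated in \cite{GLZ}.

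For \eqref{H} the kernel grows quadratically, and the known results are local in time. Pan and Wu \cite{PW} constructed local strong solutions by splitting the collision operator into a dissipative and a bounded part. Deng, Ionescu and Pusateri \cite{DIP} proved local well-posedness.

Singularity formation has been proved for other wave kinetic equations. Escobedo and Vel\'azquez \cite{EV} obtained blow-up and condensation in the isotropic Schr\"odinger case. Finite-time condensation and cascades for other isotropic 3-wave and 4-wave models are proved in \cite{SoT,ST1,ST2}. These works use monotonicity formulas which come from isotropy and from the form of the kernel. We know of no published blow-up result for \eqref{H}.

As in \cite{GIT}, we bound the collision frequencies by integrating along the resonant manifold. The scale-critical bounds show that every part of $\cQ$ but one couples only comparable scales, up to exponentially small tails. The remaining part is the straining of short waves by long waves, a diffusion of the type studied by Kraichnan \cite{Kr}. To this diffusion \emph{every} lower dyadic scale contributes equally. If the spectrum is nearly critical over many scales, the diffusion dominates and yields a Riccati equation. The idea of producing such a model equation from a profile which varies slowly across scales is borrowed from Elgindi's work on the Euler equations \cite{El}.

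\section{Main results}

We write $k=e^\tau(\cos\theta,\sin\theta)$ and
\[
c(\tau,\theta,t)=|k|^{s}n(t,k),\qquad \bc(\tau,t)=\fint c\,d\theta,\qquad D(\tau,t)=\int_{-\infty}^\tau\bc(\tau',t)^2\,d\tau' .
\]
Operators are regarded as acting on $n$ or on $c$, as convenient. The symmetries of \eqref{H} become the translations of the cylinder $\R\times\T$. We denote by $\|c\|_{N,\tau}$ the $H^N$ norm, and by $|c|_\tau$ the $C^3$ norm, on the strip $(\tau-2,\tau+2)\times\T$.

For $0<\gamma\le1$, let $W=W_\gamma(\tau)>0$ be smooth, with
\[
W=e^{s\tau}\ \text{ for }\tau\le-1,\qquad W=e^{-\gamma\tau}\ \text{ for }\tau\ge0,
\]
and with the derivatives of $\log W$ bounded uniformly in $\gamma$. Define
\[
\|c\|_{X^N}=\sup_\tau\frac{\|c\|_{N,\tau}}{W(\tau)}.
\]
We call $c$ \emph{admissible} if it belongs to every $X^N$ and $\inf c/W>0$. Equivalently, $c=We^h$, where $h$ and all its derivatives are bounded. In this case $n\approx\langle k\rangle^{-19/4-\gamma}$, so the action and the energy are finite, and the decay is subcritical for \eqref{scaling}.

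We first record a local theory adapted to this class.

\begin{theorem}\label{T1}
For every admissible datum, \eqref{H} has a unique maximal solution which is admissible at each time and belongs to $C^1([0,T_*):X^N)$ for all $N$. If $T_*<\infty$, then $\|c(t)\|_{X^8}+\|W/c(t)\|_{L^\infty}$ is unbounded on $[0,T_*)$.
\end{theorem}

Our main theorem is the following.

\begin{theorem}\label{T2}
For every $M\ge1$ there are $\sigma,\gamma_0>0$ with the following property. Let $0<\gamma\le\gamma_0$, and let $c(0)=We^h$ be admissible, with
\begin{equation}\label{data}
\|h\|_{C^8(\R\times\T)}\le M,\qquad\text{and}\qquad|\partial_\tau h|\le\gamma,\quad|\partial_\theta h|\le\sigma/4\quad\text{for }\tau\ge0 .
\end{equation}

(i) The solution blows up at a time $T_*\lesssim_M\gamma$. Moreover
\[
D(\infty,t)\approx\frac1{T_*-t},\qquad\lim_{t\to T_*}\ \sup_k|k|^{19/4}n(t,k)=\infty .
\]

(ii) The singularity forms at infinite wave number: there is $C=C(M)$ such that
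\[
|k|^j|\nabla^jn(t,k)|\le C|k|^{-19/4+C\gamma}\qquad\text{for }|k|\ge1,\quad j\le6,\quad t<T_* ,
\]
and $n$ stays bounded on $\{|k|\le1\}$.
\end{theorem}

Both theorems rest on two propositions. The first identifies the leading part of $\cQ$. For $\alpha\in\T$ let $e_\alpha=(\cos\alpha,\sin\alpha)$, and let $X_\alpha$ be the shear $(k\cdot e_\alpha)\,e_\alpha^\perp\cdot\nabla_k$ acting on $n$. Acting on $c$, it reads
\[
X_\alpha=\cos\vartheta\,\big(\sin\vartheta\,(\partial_\tau-s)+\cos\vartheta\,\partial_\theta\big),\qquad\vartheta=\theta-\alpha .
\]
Let $\mathfrak m$ be the probability measure on $(-\frac\pi2,\frac\pi2)$ proportional to $\cos^6\beta\sin^2\beta\,d\beta$, and set
\begin{equation}\label{defA}
\cA[a,b]=8\int_{-\infty}^\tau d\tau'\fint d\alpha\int\mathfrak m(d\beta)\ a(\tau',\alpha+\beta)\,b(\tau',\alpha-\beta)\,X_\alpha^2 .
\end{equation}

\begin{proposition}\label{P1}
For a suitable unit of time, which we adopt from now on,
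\[
\cQ[c]=\cA[c,c]c+\cR(c,c,c).
\]
The operator $\cR$ is trilinear, commutes with the translations of the cylinder, and satisfies
\begin{equation}\label{Rbound}
|\cR(a_1,a_2,a_3)(\tau,\theta)|\lesssim\sum_{\pi\in S_3}\sum_{j\in\mathbb Z}e^{-|j|/4}\,|a_{\pi1}|_\tau\,|a_{\pi2}|_{\tau+j}\,\big(|a_{\pi3}|_\tau+|a_{\pi3}|_{\tau+j}\big).
\end{equation}
\end{proposition}

The second proposition makes up for the derivatives lost in \eqref{Rbound}. Fix a smooth cutoff $\psi$, supported in $\{|k-(1,0)|\le\frac1{10}\}$ and equal to $1$ near $(1,0)$. For $y=(\tau,\theta)$, let $n_y(k)=e^{s\tau}n(e^\tau R_\theta k)$, where $R_\theta$ is the rotation of angle $\theta$. Define
\[
E_{N,y}=\|\psi n_y\|_{L^2}^2+\sum_{i=1,2}\|\psi\,\partial_{i}^Nn_y\|_{L^2}^2,\qquad\partial_i=\partial/\partial k^i .
\]
By interior elliptic estimates,
\begin{equation}\label{elliptic}
\|c\|_{N,\tau}^2\lesssim_N\sup_{|\tau'-\tau|\le3,\ \theta'\in\T}E_{N,(\tau',\theta')} .
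\end{equation}
Let $P_{>\Xi}$ and $P_{\le\Xi}$ be the Fourier projections on $\{|\xi|>\Xi\}$ and $\{|\xi|\le\Xi\}$. Let $\underline c(\tau)$ be the infimum of $c$ on the strip centered at $\tau$.

\begin{proposition}\label{P2}
Let $c$ be a solution as in Theorem \ref{T1}, and let $y=(\tau,\theta)$.

(i) For $N\ge8$,
\[
\partial_tE_{N,y}\le C_{N,\gamma}\,W(\tau)^2\,\|c\|^2_{X^{\lfloor N/2\rfloor+2}}\|c\|_{X^N}^2 .
\]

(ii) There are absolute constants $c_1,C,\Xi_0>0$ such that, for all $\Xi\ge\Xi_0$,
\begin{align*}
\partial_tE_{8,y}\le{}&-c_1\Xi^2\Big(\int_{-\infty}^{\tau-\log\Xi}\underline c^{\,2}\,d\tau'\Big)\sum_{i=1,2}\|P_{>\Xi}(\psi\,\partial_i^8n_y)\|_{L^2}^2\\
&+C\|c\|_{8,\tau}^2\Big(\sum_{j\le0}\|c\|_{8,\tau+j}^2+\sum_{j>0}e^{-j/4}\|c\|_{8,\tau+j}^2\Big).
\end{align*}
\end{proposition}

The propositions are proved in Sections \ref{S3} and \ref{S4}, and the theorems in Sections \ref{S5} and \ref{S6}. We first make some remarks.

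\begin{remark}
The blow-up is stable: \eqref{data} holds on an open set of admissible data in the $X^{10}$ topology. No smallness or isotropy is required for $|k|\le1$. By scaling, the unit ball can be replaced by any ball; see Section \ref{S7}.
\end{remark}

\begin{remark}
Here is the mechanism. If $c$ is independent of $\theta$ and varies slowly in $\tau$, Proposition \ref{P1} suggests the model
\[
\partial_t\bc=A\,D\,\bc,\qquad\text{hence}\qquad\partial_tD=AD^2,\qquad A:=s(s-2)=\tfrac{209}{16}.
\]
As $D(\infty,t)$ diverges, its main contribution moves to $\tau=\infty$. The difficulty is to show that slow variation and near isotropy persist in this moving region, although $\int D(\infty,t)\,dt=\infty$.
\end{remark}

\begin{remark}
The theorem needs an algebraic tail close to the critical one. It does not cover rapidly decaying data, such as those of \cite{PW}, nor strongly anisotropic tails. We also do not construct the solution after $T_*$, where the spectrum $|k|^{-4}$ is expected to appear.
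\end{remark}

\section{Proof of Proposition \ref{P1}: the structure of the collision operator}\label{S3}

We denote by $d\Gamma$ the measure $|T|^2\,\delta(k_1+k_2-k_3-k_4)\,\delta(\omega_1+\omega_2-\omega_3-\omega_4)\,dk_1\cdots dk_4$.

\subsection{The resonant manifold}

\step{Step 1: the high pair and the low pair.} In a resonant quartet, the longest wave vector is on the same side as the shortest. We can therefore label the quartet as $k+q=k'+q'$ with $|k'|\ge|k|\ge|q|\ge|q'|$. Let $a=\omega(q)$ and $b=\omega(q')$. Then $\omega(k')-\omega(k)=a-b$ and $\omega(k')+\omega(k)\ge3a-b$, so
\[
(a-b)(3a-b)\le|k'|-|k|\le a^2+b^2 .
\]
This gives $a\le2b$. Hence $|q|\le4|q'|$ and $|k'|\le\frac94|k|$. Thus every quartet consists of a \emph{high pair} $k,k'$, of size $H$, and a \emph{low pair} $q,q'$, of size $L\le H$. From now on we do not order the vectors within a pair.

\step{Step 2: parameterizing the manifold when $L\ll H$.} Put
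\[
\kappa=\tfrac12(k+k'),\qquad\mu=\tfrac12(q+q'),\qquad p=k'-k=q-q' .
\]
Outside a null set we can write uniquely
\[
p=2r\sin\beta\,e_\alpha^\perp,\qquad\mu=r\cos\beta\,e_\alpha+r\nu\,e_\alpha^\perp,\qquad r>0,\quad\alpha\in\T,\quad|\beta|<\tfrac\pi2,\quad\nu\in\R .
\]
Let $\ep=(r/|\kappa|)^{1/2}$ and $\vartheta=\arg\kappa-\alpha$. With $S(x,x')=(\omega(x)+\omega(x'))(|x|+|x'|)$, the resonance function factors as
\begin{equation}\label{res}
\omega(k)+\omega(q)-\omega(k')-\omega(q')=4r\sin\beta\,\Big[\frac{r\nu}{S(q,q')}-\frac{\kappa\cdot e_\alpha^\perp}{S(k,k')}\Big].
\end{equation}
At a zero of the bracket, $|r\nu|\lesssim L^{3/2}H^{-1/2}$. Hence $r\approx L$ and $\nu$ is small.

We call \emph{symbol} a function of $(\ep,\vartheta,\beta)$ which is smooth in $(\ep,\vartheta)$ down to $\ep=0$, with bounds uniform in $\beta$. In this section $O(\ep^j)$ denotes $\ep^j$ times a symbol. We have $S(q,q')=4r^{3/2}(1+o(1))$ as $\nu\to0$, and $S(k,k')=4|\kappa|^{3/2}(1+O(\ep))$. By the implicit function theorem, the bracket has exactly one small zero $\nu=O(\ep)$. Therefore
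\begin{equation}\label{qq}
q=r\big(e_{\alpha+\beta}+O(\ep)\big),\qquad q'=r\big(e_{\alpha-\beta}+O(\ep)\big).
\end{equation}
Note that $p$ does not depend on $\kappa$. Now $dp\,d\mu=4r^3|\sin\beta|\,dr\,d\alpha\,d\beta\,d\nu$, and the $\nu$-derivative of \eqref{res} is $r^{1/2}\sin\beta\,(1+O(\ep))$. Thus
\begin{equation}\label{measure}
d\Gamma=4|T|^2r^{5/2}(1+O(\ep))\,d\kappa\,dr\,d\alpha\,d\beta .
\end{equation}

\subsection{The interaction coefficient}

\begin{lemma}\label{LT}
On all resonant quartets, $|T|\lesssim HL^2$. For $L\ll H$, in the normalization \eqref{Webb},
\[
T=-4|\kappa|r^2\big(\cos^3\beta\cos\vartheta+O(\ep)\big).
\]
\end{lemma}

\begin{proof}
We have $\omega_+^2-|k_1+k_2|\ge2\omega_1\omega_2$. Since $|k_1-k_i|\ge|\omega_1^2-\omega_i^2|$, we also have
\[
|k_1-k_i|-(\omega_1-\omega_i)^2\ge2|\omega_1-\omega_i|\min(\omega_1,\omega_i).
\]
This gives the bound when $L\approx H$.

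Assume now that $L\ll H$, and take $(k_1,k_2,k_3,k_4)=(k,q,k',q')$. Each term of $r^{-4}\ep^6G$ is a symbol. For the fraction with $i=3$, this uses $|k_1-k_3|=2r|\sin\beta|$ and $\omega_1-\omega_3=r^{1/2}\sin\beta\,O(\ep)$. It therefore suffices to find the first nonzero term of the expansion of $G$.

Normalize $\omega(q)+\omega(q')=2$, and set
\[
w=\tfrac12(\omega(k)+\omega(k')),\qquad d=|k'|-|k|,\qquad m=\mu\cdot\kappa/|\kappa| .
\]
Then $w$ is large, $d$ is bounded, and $\omega(k')-\omega(k)=\omega(q)-\omega(q')=d/2w$. Also $\omega_+=w+1$ and $\omega_1-\omega_4=w-1$. Up to errors of size $w^{-2}$, the parallelogram law gives
\[
|\kappa|=w^2,\quad\kappa\cdot\mu=w^2m,\quad\kappa\cdot p=w^2d,\quad q\cdot q'=1-\tfrac12|p|^2,\quad|\kappa\pm\mu|=w^2\pm m .
\]
Moreover $k\cdot k'-w^4$ is bounded. Up to errors of size $w^{-1}$,
\begin{align*}
k\cdot q,\ k'\cdot q'&=w^2(m\pm\tfrac d2)-\tfrac14|p|^2,&|k||q|,\ |k'||q'|&=w^2\pm\tfrac d2(w-1)+\tfrac{d^2}{16},\\
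k'\cdot q,\ k\cdot q'&=w^2(m\pm\tfrac d2)+\tfrac14|p|^2,&|k'||q|,\ |k||q'|&=w^2\pm\tfrac d2(w+1)+\tfrac{d^2}{16}.
\end{align*}
Finally, $k\cdot q+k'\cdot q'=2\kappa\cdot\mu-\frac12|p|^2$ and $k'\cdot q+k\cdot q'=2\kappa\cdot\mu+\frac12|p|^2$ exactly.

We compute $G$ modulo terms of size $w^2$. The two terms with $i=3$ in the sum in \eqref{Webb} are negligible. The remaining terms without denominators add up to
\[
-4m(w^5+w^3)+\big(3+m^2+\tfrac14d^2\big)w^4 .
\]
The first fraction is $F(w,m)$, and the fraction with $i=4$ is $F(-w,-m)$, where
\[
F(w,m)=\frac{2(w+1)^2}{m-1-2w}\Big\{\Big(w^2(1-m)+\frac{d^2}{16}+\frac{|p|^2}4\Big)^2-\frac{d^2}4(w^2-w+1)^2\Big\}.
\]
Let $P_0=(1-m)^2-\frac14d^2$ and $P_2=(1-m)(\frac18d^2+\frac12|p|^2)-\frac34d^2$. Then
\[
F(w,m)\equiv-P_0w^5-\Big(\frac{d^2}2+\frac{3+m}2P_0\Big)w^4-\Big(P_2+\frac{3+m}4d^2+\frac{(1+m)^2}4P_0\Big)w^3 ,
\]
and so
\[
F(w,m)+F(-w,-m)\equiv4mw^5-\big(3+m^2+\tfrac14d^2\big)w^4+m|p|^2w^3 .
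\]
Altogether $G\equiv-m(4-|p|^2)w^3$. To leading order we have $r=1$, $m=\cos\beta\cos\vartheta$, $|p|=2|\sin\beta|$ and $\sqrt{\omega_1\omega_2\omega_3\omega_4}=w$. The lemma follows.
\end{proof}

\subsection{The collision frequencies}

The next lemma is the analog for \eqref{H} of the resonant manifold estimates of \cite{GIT}.

\begin{lemma}\label{Lmarg}
Restrict $d\Gamma$ to the quartets whose pairs have dyadic sizes $H$ and $L$. Then each of its four marginals is bounded by $CH^{9/2}L^7\,d\tau\,d\theta$.
\end{lemma}

\begin{proof}
For $p\ne0$ and $\Omega\in\R$, we claim that
\[
\int_{|x|\approx|x+p|\approx R}\delta\big(\omega(x+p)-\omega(x)-\Omega\big)\,dx\lesssim\frac{R^{5/2}}{|p|}.
\]
Indeed, the map $\nabla\omega$ has the inverse $v\mapsto v/(4|v|^3)$. Hence the gradient of the phase is $\gtrsim|p|R^{-3/2}$. The level set lies in an algebraic curve of bounded degree, so by Crofton's formula its length in this region is $\lesssim R$. This proves the claim.

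Now fix one of the four waves and the vector $p$, where $|p|\lesssim L$. This fixes the other wave of the same pair, and the opposite pair moves along such a curve. We use $|T|^2\lesssim H^2L^4$, $\int_{|p|\lesssim L}dp/|p|\lesssim L$ and $dk=|k|^2d\tau\,d\theta$. We obtain the bound $H^4L^{15/2}$ for a high wave, and $H^{9/2}L^7$ for a low wave.
\end{proof}

\subsection{The decomposition of $\cQ$}

Let $\chi_0$ be a smooth nonincreasing cutoff, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For a small absolute constant $\ep_0$, set
\[
\chi=\chi_0\Big(\frac{|q|^2+|q'|^2}{\ep_0^4|\kappa|^2}\Big).
\]
When the output wave $k$ is high, the bracket in \eqref{H} equals
\[
n(q)n(q')\big(n(k')-n(k)\big)+n(k)n(k')\big(n(q')-n(q)\big).
\]
Let $\cL[c,c]c$ be the contribution to $\cQ$ of the first product, multiplied by $\chi$. It occurs twice, according to whether $k'=k_3$ or $k'=k_4$. Define $\cN(c,c,c)=\cQ[c]-\cL[c,c]c$.

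\step{Step 1: the operator $\cN$.} Each cubic monomial in $\cN$ contains at least one wave from each pair. If the output is high and $H/L$ is large, it contains two high waves. We pass from $n$ to $c$ and apply Lemma \ref{Lmarg}. When $H/L$ is large, the possible terms carry the following factors:
\begin{center}
\begin{tabular}{lll}
output&inputs&factor\\\hline
high&high, high, low&$H^{-2}\cdot H^{9/2}L^7\cdot H^{-s}L^{-s}=(L/H)^{9/4}$\\
low&low, high, high&$L^{-2}\cdot H^{9/2}L^7\cdot H^{-2s}=(L/H)^{5}$\\
low&low, low, high&$L^{-2}\cdot H^{9/2}L^7\cdot H^{-s}L^{-s}=(L/H)^{1/4}$
\end{tabular}
\end{center}
When $H/L$ is bounded, so are all the factors. Hence $\cN$ satisfies \eqref{Rbound}, with $L^\infty$ norms in place of $C^3$ norms. We can also apply the Cauchy--Schwarz inequality in $d\Gamma$ to a test function and one input. This gives:
\begin{equation}\label{NL2}
\parbox{12cm}{\centering the same bound holds when the output on $\{|\tau'-\tau|\le\frac15\}$ and any one input\\ are measured in $L^2$, and the two other inputs in $L^\infty$.}
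\end{equation}

\step{Step 2: the operator $\cL$.} Write $[u](\kappa)=u(\kappa+\frac p2)-u(\kappa-\frac p2)$ and $r=e^{\tau'}$. We symmetrize under $(k,q)\leftrightarrow(k',q')$ and use \eqref{measure} and Lemma \ref{LT}. For functions $u,v$ of $k$, this gives
\begin{equation}\label{weak}
\int v\,\cL[a,b]u\,dk=-\int d\tau'\,d\alpha\,d\beta\ r^{-2}\int J\,[u]\,[v]\,d\kappa ,
\end{equation}
where
\begin{equation}\label{defJ}
J=C_*\,\chi\,|\kappa|^2\big(\cos^6\beta\cos^2\vartheta+O(\ep)\big)\,a(q)\,b(q').
\end{equation}
Here $C_*>0$ is a constant, and $a,b$ are functions on the cylinder, evaluated at the points representing $q,q'$. The coefficient of $a(q)b(q')$ is nonnegative. In strong form,
\begin{equation}\label{strong}
\cL[a,b]u(k)=\int d\tau'\,d\alpha\,d\beta\ r^{-2}\Big\{\big(J[u]\big)\big(k+\tfrac p2\big)-\big(J[u]\big)\big(k-\tfrac p2\big)\Big\}.
\end{equation}

By scaling we may assume that $|k|=1$, so that $r\approx\ep^2$. By Taylor's formula, the braces equal $p\cdot\nabla(J\,p\cdot\nabla u)(k)$, up to an error $\lesssim r^3\|J\|_{C^2}\|u\|_{C^3}$. By \eqref{qq}, the $C^1$ distance in $\kappa$ between $J$ and
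\[
J_0=C_*(\kappa\cdot e_\alpha)^2\cos^6\beta\ a(\tau',\alpha+\beta)\,b(\tau',\alpha-\beta)
\]
is $\lesssim\ep\,|a|_{\tau'}|b|_{\tau'}$ for all $\tau'\le0$. This remains true where $\chi\neq1$, since $\ep\gtrsim1$ there. As $e_\alpha^\perp\cdot\nabla$ annihilates $k\cdot e_\alpha$,
\[
r^{-2}\,p\cdot\nabla(J_0\,p\cdot\nabla u)=4C_*\cos^6\beta\sin^2\beta\ a(\tau',\alpha+\beta)\,b(\tau',\alpha-\beta)\,X_\alpha^2u .
\]
We choose the unit of time so that the integral of this expression over $\tau'\le0$, $\alpha$ and $\beta$ is $\cA[a,b]u$. Since $\ep\approx e^{\tau'/2}$, the difference $\cL-\cA$ satisfies \eqref{Rbound}. All the operators above commute with dilations and rotations. Proposition \ref{P1} follows with $\cR=\cN+\cL-\cA$. \qed

\section{Proof of Proposition \ref{P2}: energy estimates}\label{S4}

By symmetry we may take $y=(0,0)$. Below, $\partial$ is one of the two Cartesian derivatives, and $\|u\|_N$ is the $H^N$ norm on $\{\frac12<|k|<2\}$.

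\subsection{The operator $\cN$}

The operator $\cN$ commutes with translations, so it obeys the Leibniz rule for $\partial_\tau$ and $\partial_\theta$. We measure the factor with the most derivatives in $L^2$, and the two others in $L^\infty$. Then \eqref{NL2} and the Sobolev embedding show that the contribution of $\cN$ satisfies (i) and (ii).

\subsection{The operator $\cL$}

\step{Step 1: a Schur bound.} Fix $k$, $\beta$ and $|t|\le\frac12$, and let $\kappa=k-tp$. By \eqref{qq}, the map $(\tau',\alpha)\mapsto(\log|q|,\arg q)$ is $C^1$-close to a translation, and the same holds for $q'$. By the Cauchy--Schwarz inequality,
\[
\sup_k\int|\partial^iJ(k-tp)|\,d\tau'\,d\alpha\,d\beta\lesssim S_i:=\sum_{i_1+i_2\le i}\ \sum_{j\le0}\|a\|_{i_1,j}\|b\|_{i_2,j}.
\]
Hence, for $|t|,|t'|\le\frac12$ and $F,F'$ supported in $\{\frac12<|k|<2\}$,
\begin{equation}\label{Schur}
\int|\partial^iJ(\kappa)|\,|F(\kappa+tp)|\,|F'(\kappa+t'p)|\,d\kappa\,d\tau'\,d\alpha\,d\beta\lesssim S_i\|F\|_{L^2}\|F'\|_{L^2}.
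\end{equation}
We always use this together with $|[u](\kappa)|\le2r\int_{-1/2}^{1/2}|\nabla u(\kappa+tp)|\,dt$. Thus each difference cancels one factor $r^{-1}$ in \eqref{weak}, at the cost of one derivative. In particular, \eqref{strong} gives
\begin{equation}\label{L2}
\|\psi\,\cL[a,b]u\|_{L^2}\lesssim S_1\|u\|_2 .
\end{equation}
This controls the first term of $E_{N,y}$.

\step{Step 2: commutators.} Let $N\ge2$. Since $p$ is independent of $\kappa$, the derivative $\partial$ commutes with $[\,\cdot\,]$. Therefore
\[
\int\psi^2\partial^Nv\ \partial^N\cL[a,b]u\,dk=-\sum_{i=0}^N\binom NiI_i,\qquad I_i=\int r^{-2}\,\partial^iJ\,[\partial^{N-i}u]\,[\psi^2\partial^Nv],
\]
where $I_i$ is an integral in $\kappa,\tau',\alpha,\beta$.

In $\partial^NJ$ we first separate the terms containing a derivative of order $N$ of $a$ or of $b$. By \eqref{qq}, they carry a factor $\ep^N\lesssim r$. We can thus estimate them without using the difference in $[\psi^2\partial^Nv]$. They contribute $\lesssim S_N\|u\|_1\|v\|_N$. The rest of $\partial^NJ$ can be differentiated once more, with at most $N$ derivatives falling on each of $a$ and $b$.

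In all remaining terms we write
\[
[\psi^2\partial^Nv]=\psi^2\,\partial[\partial^{N-1}v]+\text{error},\qquad|\text{error}|\lesssim r\sum_\pm|\partial^Nv(\kappa\pm\tfrac p2)| .
\]
The error contributes $\lesssim S_i\|u\|_{N-i+1}\|v\|_N$. In the main term we integrate by parts in $\kappa$, and obtain
\[
-\int r^{-2}\,\partial\big(\psi^2\,\partial^iJ\,[\partial^{N-i}u]\big)\,[\partial^{N-1}v].
\]
Let $S'_{i+1}$ be the part of $S_{i+1}$ with $i_1,i_2\le N$. Then \eqref{Schur} gives
\begin{equation}\label{Ii}
|I_i|\lesssim S'_{i+1}\|u\|_{N-i+2}\|v\|_N,\qquad0\le i\le N .
\end{equation}

When $u=v$, we can do better for $i=0$ and $i=1$. For $i=1$ the main term equals
\[
-\frac12\int r^{-2}\,\partial(\psi^2\partial J)\,[\partial^{N-1}u]^2,
\]
so that $|I_1|\lesssim S_2\|u\|_N^2$. For $i=0$ we put $U=\partial^Nu$ and use the identity
\[
[U]\,[\psi^2U]=[\psi U]^2-U(\kappa+\tfrac p2)\,U(\kappa-\tfrac p2)\,[\psi]^2 .
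\]
It gives
\begin{equation}\label{I0}
I_0\ge\mathfrak D(\psi U)-CS_0\|u\|_N^2,\qquad\mathfrak D(F):=\int r^{-2}J\,[F]^2 ,
\end{equation}
and $\mathfrak D\ge0$ if $a,b\ge0$.

Now take $a=b=c$ and $u=v=n$. Apart from $\mathfrak D$ and the factor $\|v\|_N$, each bound above contains three norms. Their orders are at most $N$ and add up to at most $N+3$. So at most one of them exceeds $\lfloor N/2\rfloor+2$. Since $\sum_jW(\tau+j)^2\lesssim_\gamma1$, this proves (i). It also proves (ii), with the negative term replaced by $-2\sum_i\mathfrak D(\psi\partial_i^8n)$.

\step{Step 3: coercivity.} Let $F$ be supported in the support of $\psi$. Restrict the integral defining $\mathfrak D(F)$ to
\[
|\alpha|\le\tfrac\pi4,\qquad\tfrac\pi6\le\beta\le\tfrac\pi3,\qquad r\le\Xi^{-1}.
\]
If $\Xi_0$ is large, \eqref{defJ} gives $J\gtrsim\underline c(\tau')^2$ on the support of $[F]$. The vector $p/r$ ranges over a fixed set with nonempty interior. Hence, for $|\xi|>\Xi$,
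\[
r^{-2}\int|e^{ip\cdot\xi}-1|^2\,d\alpha\,d\beta\gtrsim\min(|\xi|^2,r^{-2})\ge\Xi^2 .
\]
Plancherel's theorem completes the proof of (ii). \qed

\section{Proof of Theorem \ref{T1}}\label{S5}

\step{Step 1: existence.} For small $\lambda>0$, define $\cL^\lambda$ by inserting in \eqref{defJ} the factor
\[
1-\chi_0\Big(\frac{|q|^2+|q'|^2}{\lambda|\kappa|^2}\Big).
\]
The operator $\cL^\lambda$ couples only comparable scales, so it obeys the same bounds as $\cN$, with constants depending on $\lambda$. Thus $\partial_tc=\cL^\lambda[c,c]c+\cN(c,c,c)$ is an ordinary differential equation in each $X^N$, $N\ge8$.

The new factor is nonnegative, and its $\kappa$-derivatives are bounded uniformly in $\lambda$. Proposition \ref{P2}(i) therefore holds uniformly in $\lambda$ as long as $c\ge0$. By \eqref{strong}, so does the bound $|\partial_tc|\lesssim_\gamma W\|c\|_{X^8}^3$.

We combine these estimates with \eqref{elliptic}. On a time interval depending only on $\gamma$ and on $\|c(0)\|_{X^8}+\|W/c(0)\|_{L^\infty}$, they bound $\|c\|_{X^8}$ and $\|W/c\|_{L^\infty}$ uniformly in $\lambda$. By induction on $N$ and Gronwall's inequality, every $X^N$ norm is bounded on the same interval.

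By the Leibniz rule, the right-hand side of the equation is then bounded in every $X^N$. The Arzel\`a--Ascoli theorem and dominated convergence give a solution as $\lambda\to0$. It is Lipschitz in time with values in each $X^N$, hence $C^1$ by the equation. The continuation criterion follows from the form of the existence time.

\step{Step 2: uniqueness.} The difference $u=c-\tilde c$ of two solutions satisfies
\[
\partial_tu=\cL[c,c]u+\cL[u,c]\tilde c+\cL[\tilde c,u]\tilde c+\cN(c,c,c)-\cN(\tilde c,\tilde c,\tilde c).
\]
We estimate the energies $E_{2,y}$ of $u$. For the first term we use Section \ref{S4} with $N=2$, including the improved bounds on $I_0$ and $I_1$. For the next two we use \eqref{L2} and \eqref{Ii}, which require only two derivatives of $u$. For the last two we use \eqref{NL2}, with $u$ measured in $L^2$. We obtain
\[
\partial_tE_{2,y}\lesssim W(\tau)^2\|u\|_{X^2}^2 .
\]
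By \eqref{elliptic} and Gronwall's inequality, $u=0$. \qed

\section{Proof of Theorem \ref{T2}}\label{S6}

Let $\Lambda(\tau,t)=\bc(\tau,t)$ for $\tau\ge0$, and $\Lambda=W$ for $\tau<0$. For $\tau\ge0$, define
\[
\eta=\frac c\bc-1=\sum_{\ell\ne0}a_\ell e^{i\ell\theta},\qquad z=\frac{\partial_\tau c}c,\qquad\tD=D+\frac1\gamma,\qquad B=\frac{\bc^{\,2}}{\tD}.
\]
Let $\eta^\flat$ be $\eta$ with the modes $\ell=\pm2,\pm4$ removed. Norms on $\T$ refer to the normalized measure.

Let $t_*=e^{2M}\gamma$. We assume that on an interval $[0,T]$, with $T<T_*$ and $T\le t_*$,
\begin{align}
&\|c\|_{8,\tau}\le M_1\Lambda(\tau)\ \text{ for all }\tau,\qquad\tfrac12e^{-M}\le\bc(0,t)\le2e^M,\label{B1}\\
&|a_2|,\ |a_4|,\ \|\eta^\flat\|_{L^2(\T)}\le2\sigma\ \text{ for }\tau\ge0,\label{B2}\\
&|z|\le\gamma^{1/2},\quad B\le\gamma^{1/2}\ \text{ for }\tau\ge0 .\label{B3}
\end{align}
The constants are chosen in the order $M_1$, $\Xi$, $\sigma$, $\gamma_0$, and all depend only on $M$. Implicit constants may depend on $M$ and $M_1$, but not on the later choices unless indicated. We assume that $\gamma^{1/5}\le\sigma^{3/2}$.

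By \eqref{data}, at $t=0$ we have
\[
\|c\|_{8,\tau}\le C(M)\Lambda,\qquad|\eta|\le\sigma,\qquad|z|\le2\gamma,\qquad B\le e^{2M}\gamma .
\]
The quantities in \eqref{B1}--\eqref{B3}, with the first one divided by $\Lambda$, are continuous in $t$ uniformly in $\tau$. If we improve these bounds, they therefore hold for all $t<\min(T_*,t_*)$.

\step{Step 1: first consequences.} By \eqref{B3}, $|\partial_\tau\log\bc|\le\gamma^{1/2}$ for $\tau\ge0$. In particular $\Lambda(\tau')\le C(M)\Lambda(\tau)$ whenever $|\tau-\tau'|\le5$. We interpolate \eqref{B2} and \eqref{B3} with \eqref{B1}, using $H^8\subset C^6$. For $\tau\ge0$ this gives
\begin{equation}\label{interp}
\|\eta\|_{C^2(\T)}\lesssim\sigma^{1/2},\qquad\|\partial_\tau c\|_{C^3([\tau,\tau+1]\times\T)}\lesssim\gamma^{1/5}\bc(\tau).
\end{equation}
In particular $c\ge\bc/2$ for $\tau\ge0$.

Let $\rho(\tau)=\sum_je^{-|j|/4}\Lambda(\tau+j)^2$. Then $\rho\lesssim1$ for $\tau\le1$. For $\tau\ge0$,
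\begin{equation}\label{rho}
\rho\lesssim\bc^{\,2}+1\lesssim\gamma^{1/2}\tD=\gamma^{1/2}D+\gamma^{-1/2}.
\end{equation}
By Proposition \ref{P1}, $|\cR(c,c,c)|\lesssim\rho\Lambda$.

For $\tau\le1$ we have $D\lesssim1$. Propositions \ref{P1} and \ref{P2}(ii) then give $|\partial_tc|\lesssim W$ and $\partial_tE_{8,y}\lesssim W^2$. Since $T\lesssim\gamma$,
\begin{equation}\label{bulk}
|c(t)-c(0)|\lesssim\gamma W,\qquad E_{8,y}(t)\le E_{8,y}(0)+C\gamma W^2\qquad(\tau\le1).
\end{equation}
This improves the bound on $\bc(0,t)$ in \eqref{B1}.

\step{Step 2: the anisotropy.} Let $\tau\ge0$, and let $Y_\alpha=\cos^2\vartheta\,\partial_\theta-s\sin\vartheta\cos\vartheta$. By \eqref{interp}, $X_\alpha^2c=Y_\alpha^2c+O(\gamma^{1/5}\bc)$, where $O(\cdot)$ now has its usual meaning. A direct computation gives
\[
8\fint Y_\alpha^2\,d\alpha=A+3\partial_\theta^2,\qquad8\,Y_\alpha^21=A-4s\cos2\vartheta-s(s+2)\cos4\vartheta .
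\]
Under $\mathfrak m$, the variable $\cos^2\beta$ has the Beta$(\frac72,\frac32)$ law. Its first two moments are $\frac7{10}$ and $\frac{21}{40}$. Hence
\[
\int\cos2\beta\,d\mathfrak m=\tfrac25,\qquad\int\cos4\beta\,d\mathfrak m=-\tfrac25 .
\]

We insert $c=\bc(1+\eta)$ in all three slots of $\cA[c,c]c$. The region $\tau'<0$ contributes $O(\bc)$. By \eqref{B2} and \eqref{interp}, the terms of degree at least two in $\eta$ contribute $O(\sigma^{3/2}D\bc)$. With \eqref{rho}, we find, uniformly in $\theta$,
\[
\frac{\partial_tc}{\bc}=D\,(A+3\partial_\theta^2)(1+\eta)+\sum_{\ell=\pm2,\pm4}f_\ell\,e^{i\ell\theta}\int_0^\tau\bc^{\,2}a_\ell\,d\tau'+O(\mathcal E).
\]
Here
\[
\mathcal E=\sigma^{3/2}D+\gamma^{-1/2},\qquad f_{\pm2}=-\tfrac{8s}5=-\tfrac{38}5,\qquad f_{\pm4}=\tfrac{2s(s+2)}5=\tfrac{513}{40}.
\]
Taking the mean in $\theta$ gives
\begin{equation}\label{mean}
\partial_t\log\bc=AD+O(\mathcal E).
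\end{equation}
It follows that
\begin{align*}
\partial_t|a_\ell|&\le-3\ell^2D|a_\ell|+2\sigma|f_\ell|D+C\mathcal E\qquad(\ell=2,4),\\
\partial_t\|\eta^\flat\|_{L^2}&\le-3D\|\eta^\flat\|_{L^2}+C\mathcal E .
\end{align*}
The damping beats the feedback, because
\[
\frac{|f_2|}{12}=\frac{19}{30}<\frac23,\qquad\frac{|f_4|}{48}<\frac23 .
\]
For small $\sigma$, the derivative of each of the three quantities in \eqref{B2} is thus at most $C\gamma^{-1/2}$ whenever that quantity exceeds $\frac32\sigma$. Each is therefore bounded by $\frac32\sigma+C\gamma^{1/2}$. This improves \eqref{B2}.

\step{Step 3: the top-order norm.} Let $y=(\tau,\theta)$ with $\tau\ge1$, and put $F=E_{8,y}/\bc(\tau)^2$. By \eqref{B1}, $F\lesssim1$. By \eqref{interp} and \eqref{B3}, on the support of $\psi$,
\[
n_y=\bc(\tau)\big(|k|^{-s}+O(\sigma^{1/2})\big).
\]
We have $\|P_{\le\Xi}(\psi\,\partial_i^8g)\|_{L^2}\lesssim\Xi^8\|g\|_{L^2(\operatorname{supp}\psi)}$. Hence, if $\sigma$ is small in terms of $\Xi$,
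\[
\sum_i\|P_{>\Xi}(\psi\,\partial_i^8n_y)\|_{L^2}^2\ge(F-C_0)\,\bc^{\,2},
\]
where $C_0$ is an \emph{absolute} constant. Since $\underline c\ge\bc/3$ on $\{\tau'\ge2\}$, we also have
\[
\int_{-\infty}^{\tau-\log\Xi}\underline c^{\,2}\,d\tau'\ge\tfrac19D-C_\Xi(\bc^{\,2}+1).
\]
Proposition \ref{P2}(ii), together with \eqref{rho} and \eqref{mean}, now gives
\[
\partial_tF\le-\tfrac19c_1\Xi^2D\,(F-C_0)+CD+C_\Xi\big(\gamma^{1/2}D+\gamma^{-1/2}\big).
\]
Choose $\Xi$ so that $\frac19c_1\Xi^2\ge C+1$, and $\gamma$ so small that $C_\Xi\gamma^{1/2}\le1$. Then $\partial_tF\le C_\Xi\gamma^{-1/2}$ whenever $F\ge C_0+1$. Therefore
\[
F(t)\le\max\big(F(0),C_0+1\big)+1 .
\]
With \eqref{bulk} and \eqref{elliptic}, we get $\|c\|_{8,\tau}\le C(M)\Lambda(\tau)$ for all $\tau$. This constant is independent of $M_1$. Taking $M_1=2C(M)$ improves \eqref{B1}.

\step{Step 4: evolution of $z$ and $B$.} We differentiate the equation in $\tau$. The operators $X_\alpha$ commute with $\partial_\tau$, so $\cA=\cA[c,c]$ depends on $\tau$ only through the upper limit in \eqref{defA}. Let $\cA'$ be the corresponding derivative, and write $\cR=\cR(c,c,c)$. For $\tau\ge0$,
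\[
\partial_tz-\cM z=\frac{\cA'c}c+\frac{\partial_\tau\cR-z\cR}c,\qquad\cM u:=\frac{\cA(cu)-u\,\cA c}c .
\]
Let $V_\alpha$ be the first-order part of $X_\alpha$. Then $\cM$ is an average, with nonnegative weights of total mass $\lesssim D+1$, of the operators
\[
V_\alpha^2+2\,\frac{X_\alpha c}{c}\,V_\alpha .
\]
So $\cM$ is degenerate elliptic and has no zeroth-order term. Its coefficients are bounded on $[0,T]$. The maximum principle therefore applies to $\partial_t-\cM$, for bounded functions on $\{\tau\ge0\}$.

By \eqref{interp}, $\cA'c/c=(A+O(\sigma^{1/2}))\,\bc^{\,2}$. By translation invariance, $\partial_\tau\cR$ is a sum of three terms, in each of which one input is $\partial_\tau c$. This input is small on the strips contained in $\{\tau'\ge0\}$, by \eqref{interp}. On the other strips it is $O(W)$. Thus \eqref{Rbound} gives
\[
\frac{|\partial_\tau\cR|+|z\cR|}{c}\lesssim\gamma^{1/5}\bc^{\,2}+\bc+1 .
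\]
Using $\bc\le\sigma^{1/2}\bc^{\,2}+\sigma^{-1/2}$, we conclude that
\begin{equation}\label{zeq}
(\partial_t-\cM)z=\big(A+O(\sigma^{1/2})\big)\bc^{\,2}+O_\sigma(1).
\end{equation}

Next, $\mathcal E\lesssim\sigma^{1/2}\tD$. Multiply \eqref{mean} by $2\bc^{\,2}$ and integrate in $\tau$, using $|\partial_tc|\lesssim W$ for $\tau<0$. We get
\begin{equation}\label{Deq}
\partial_tD=AD^2+O(\sigma^{1/2}\tD^2),\qquad0\le\tau\le\infty .
\end{equation}
Hence
\[
\partial_tB=B\Big(2AD-\frac{AD^2}{\tD}+O(\sigma^{1/2}\tD)\Big).
\]
On the other hand,
\begin{equation}\label{Btau}
\partial_\tau\log B=2\,\partial_\tau\log\bc-B .
\end{equation}
By \eqref{interp} and \eqref{B3}, this gives $|\partial_\tau B|+|\partial_\tau^2B|\lesssim\gamma^{1/5}B$. Thus $|\cM B|\lesssim\gamma^{1/5}\bc^{\,2}$, and
\begin{equation}\label{Beq}
(\partial_t-\cM)B=\Big(A-\frac A{(\gamma\tD)^2}+O(\sigma^{1/2})\Big)\bc^{\,2}.
\end{equation}

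\step{Step 5: slow variation persists.} On the boundary $\tau=0$ we have $D\lesssim1$, so \eqref{zeq} gives $|\partial_tz|\lesssim_\sigma1$. Therefore $|z|+B\lesssim_\sigma\gamma$ both on $\{\tau=0\}$ and on $\{t=0\}$.

For $C_1=C_1(M,\sigma)$ large, the function
\[
\Phi_-=z-\tfrac34B+C_1(t+\gamma)
\]
is nonnegative on these two sets. By \eqref{zeq} and \eqref{Beq}, $(\partial_t-\cM)\Phi_-\ge0$. Hence $\Phi_-\ge0$, and so
\begin{equation}\label{zlow}
z\ge\tfrac34B-C_2\gamma\qquad(\tau\ge0),
\end{equation}
where $C_2=C_1(e^{2M}+1)$. The same lower bound holds for $\partial_\tau\log\bc$, which is a weighted average of $z$. Then \eqref{Btau} yields
\[
\partial_\tau\log B\ge\tfrac12B-2C_2\gamma .
\]
If $B>4C_2\gamma$ at some point, then $B$ increases with $\tau$ from that point on. This is impossible, because at each fixed time $B\to0$ as $\tau\to\infty$. Therefore
\begin{equation}\label{Bsmall}
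B\le4C_2\gamma .
\end{equation}

It follows that $\bc^{\,2}(\gamma\tD)^{-2}\le B/\gamma\le4C_2$. For $C_3$ large, the maximum principle now applies to
\[
\Phi_+=2B-z+C_3(t+\gamma).
\]
Together with \eqref{zlow}, it gives $|z|\le C_4\gamma$, with $C_4=C_4(M,\sigma)$. For small $\gamma$, this bound and \eqref{Bsmall} improve \eqref{B3}. The bootstrap is closed.

\step{Step 6: blow-up.} Let $D_\infty(t)=D(\infty,t)$. We have $D_\infty(0)\ge e^{-2M}/(2\gamma)$. As long as $D_\infty\ge D_\infty(0)/2$, it follows that $\tD(\infty,t)\lesssim D_\infty$. Since $12<A<14$, for small $\sigma$ the estimate \eqref{Deq} gives
\begin{equation}\label{Ric}
12D_\infty^2\le\partial_tD_\infty\le14D_\infty^2\qquad\text{for }t<\min(T_*,t_*).
\end{equation}
As $D_\infty$ is finite before $T_*$, this forces
\[
T_*\le\frac1{12D_\infty(0)}\le\frac{t_*}6 .
\]

Suppose that $D_\infty$ were bounded on $[0,T_*)$. Then \eqref{mean} would give $\bc\approx W$ for $\tau\ge0$, uniformly in time. By \eqref{B1}, \eqref{interp} and \eqref{bulk}, both $\|c\|_{X^8}$ and $\|W/c\|_{L^\infty}$ would be bounded. This contradicts Theorem \ref{T1}. So $D_\infty\to\infty$, and \eqref{Ric} gives
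\[
\frac1{14(T_*-t)}\le D_\infty(t)\le\frac1{12(T_*-t)} .
\]

Let $R=D_\infty(t)/D_\infty(0)$. By \eqref{Ric}, $\int_0^tD_\infty\,dt'\le\frac1{12}\log R$. Hence \eqref{mean} gives $\bc(\tau,t)\lesssim R^Ce^{-\gamma\tau}$ for $\tau\ge0$. Splitting the integral defining $D_\infty$ at $\tau=C\gamma^{-1}\log R$, we obtain
\[
R\lesssim1+\log R\cdot\sup_\tau\bc^{\,2}.
\]
Thus $\sup c\to\infty$ as $t\to T_*$, which completes the proof of (i).

Finally, $\partial_\tau\log\tD=B\le4C_2\gamma$, and $\tD\lesssim1/\gamma$ at $\tau=0$. Therefore
\[
\bc^{\,2}=B\tD\lesssim C_2\,e^{4C_2\gamma\tau}\qquad(\tau\ge0,\ t<T_*).
\]
With \eqref{B1} and \eqref{bulk}, this proves (ii). \qed

\section{Further results}\label{S7}

Every smooth compactly supported spectrum, however anisotropic, can be made to blow up by a perturbation which is arbitrarily small in the scale-critical norm.

\begin{corollary}
Let $0\le n_*\in C_c^\infty(\R^2)$ and $\epsilon>0$. For all sufficiently small $\gamma$, the solution of \eqref{H} with datum
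\[
n_*(k)+\epsilon\,|k|^{-19/4}\,W_\gamma(\log|k|)
\]
blows up at a time $T_*\lesssim_{n_*,\epsilon}\gamma$. The same holds for all admissible data in an $X^{10}$ neighborhood of this one.
\end{corollary}

\begin{proof}
Choose $\lambda\ge1$ such that $n_*$ is supported in $\{|k|<\lambda\}$, and apply \eqref{scaling}. The rescaled datum has the form $c=We^h$, where $h$ is constant for $\tau\ge0$, and $\|h\|_{C^8}$ is bounded uniformly in $\gamma$. Theorem \ref{T2} applies to it and to its small perturbations.
\end{proof}

These data remain bounded in the critical norms $\sup_k\langle k\rangle^{19/4}|k|^j|\nabla^jn|$ as $\gamma\to0$, while their lifespans tend to zero. The lifespan of smooth solutions of \eqref{H} therefore cannot be bounded below in terms of these norms. In this sense the exponent $19/4$ in Theorem \ref{T1} is sharp.

\end{document}
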